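\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introquest}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rs}{\hat{\sigma}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Aspherical 4-manifolds beyond the BMY line]
{Aspherical 4-manifolds beyond the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for some constant $\lambda<3$, every pair of integers
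$(\chi,\sigma)$ of equal parity with $\chi\geq\lambda|\sigma|$ is realized by a
closed oriented aspherical smooth 4-manifold. Hence every Euler characteristic
greater than 1 occurs, and the inequality $\chi\geq3|\sigma|$ fails for
aspherical 4-manifolds. This falls short of Capovilla's statement that
$\chi=\sigma=n$ occurs for every $n$, which we neither prove nor disprove. We
show that the argument given for that statement is incorrect: one of its
building blocks does not exist, and no $L^2$-acyclic block can take its place.
\end{abstract}

\maketitle

\section{Introduction}

Asphericity is expected to tie the signature $\sigma(X)$ of a closed oriented
4-manifold $X$ to its Euler characteristic $\chi(X)$. Atiyah's $L^2$-index
theorem \cite{Ati76} gives
\begin{equation}\label{eq:atiyah}
|\sigma(X)|\leq b_2^{(2)}(X),
\end{equation}
and according to the Singer conjecture all other $L^2$-Betti numbers vanish when
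$X$ is aspherical. Together these yield $\chi(X)\geq|\sigma(X)|$
\cite[Theorem~5.1]{Lue94}. A proof of the Singer conjecture in dimension 4 has
recently been announced \cite{OAI26}. One may ask whether equality is attained.

\begin{introquest}\label{q:line}
Given $n\geq1$, is there a closed oriented connected aspherical smooth
4-manifold with $\chi=\sigma=n$?
\end{introquest}

Up to orientation, the case $n=1$ is Conjecture~1 of Edmonds \cite{Edm20}
combined with the inequality above. An affirmative answer for all $n$ is the main
theorem of Capovilla's paper \cite{Cap25}, and the aim of this note was to give a
simpler proof of it. \emph{We do not achieve this aim.} The proof in
\cite{Cap25} contains an error, located in Remark~\ref{rem:error}, and
Theorem~\ref{thm:obstruction} shows that the block affected by it cannot exist.
To our knowledge, Question~\ref{q:line} is therefore open for every $n\geq1$.
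What we can prove is the following.

\begin{introthm}\label{thm:main}
There is a constant $0<\lambda<3$ with the following property. For all integers
$a,b$ with $a\equiv b\pmod 2$ and $a\geq\lambda|b|$, there is a closed oriented
connected aspherical smooth 4-manifold $X$ with $\chi(X)=a$ and $\sigma(X)=b$.
\end{introthm}

The parity condition is forced by Poincar\'e duality. Our constant $\lambda$ is
not explicit and is close to 3, whereas Question~\ref{q:line} would require
$\lambda=1$. Still, Theorem~\ref{thm:main} restores two of the consequences drawn
in \cite{Cap25}.

\begin{introcor}\label{cor:main}
Every integer $n\geq2$ is the Euler characteristic of a closed oriented connected
aspherical smooth 4-manifold. Moreover, $3\sigma-\chi$ takes arbitrarily large
values on such manifolds.
\end{introcor}

\begin{proof}
For the first assertion take $(a,b)=(n,0)$ or $(n,1)$, according to the parity of
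$n$. For the second take $a=3b-2j$, with $b$ large compared to $j$.
\end{proof}

The Euler characteristics left open in \cite{Edm20} are 1, 5, 7 and 11, so only 1
remains. The second assertion shows that the Bogomolov--Miyaoka--Yau type
inequality $\chi\geq3|\sigma|$ does not extend to all aspherical 4-manifolds
(compare \cite[Conjecture~4]{Edm20}). Di Cerbo and Golla proved it for the
geometrically decomposable ones \cite{DCG}.

\medskip

As in \cite{Edm20,DCG,Cap25}, our manifolds are assembled from pieces with
boundary. All manifolds are smooth. An \emph{aspherical filling} of a closed
oriented 3-manifold $M$ with aspherical components is a compact oriented connected
aspherical 4-manifold $W$ with $\partial W=M$ in which every component of $M$ is
$\pi_1$-injective. Suppose that a connected manifold is obtained from aspherical
fillings by identifying pairs of boundary components, reversing orientations. Then
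it is aspherical and each piece is $\pi_1$-injective in it
\cite[Theorem~1B.11]{Hat02}. Its Euler characteristic is the sum of those of the
pieces, and by Novikov additivity the same holds for the signature
\cite[Section~7]{AS68}.

We use three pieces. Two of them are a cusped ball quotient found by Hirzebruch
\cite{Hir84} and a torus bundle over a surface. They suffice for the region
$a\geq3|b|$, by a short argument with no semi-bundles and no appeal to Wall's
non-additivity formula. This part is close to earlier work. Di Cerbo and Golla
glued ball quotients to torus bundles to realize $\chi=3\sigma=12m$
\cite[Section~4]{DCG}, and we take from \cite[Section~2]{Cap25} the use of the
abelianization of $\SL_2(\Z)$.

The third piece takes us across the line $a=3b$. It is the quotient of a
complex hyperbolic surface by complex conjugation. To prove that it is aspherical
we adapt the windmill argument of Dahmani, Guirardel and Osin
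\cite[Chapter~5]{DGO17} for Gromov's rotating families. The closest result we know
is due to Coulon \cite{Cou11}, who obtained aspherical polyhedra by coning off
real hyperbolic submanifolds of ball quotients. The idea of changing the angle
around a totally geodesic submanifold with a wide collar goes back to Gromov and
Thurston \cite{GT87}. For the quotient of one particular compact ball quotient by
conjugation, see \cite{SS26}.

\medskip

The construction of \cite{Cap25} rests on special cases of the following question,
which comes from \cite{Edm20}.

\begin{introquest}\label{q:fill}
Can an aspherical filling of a closed oriented aspherical 3-manifold always be
chosen with $\chi=0$?
\end{introquest}

Let $\nu_k$ be the oriented disk bundle over the torus whose zero section has
self-intersection $k$, and let $M_k=\partial\nu_k$. A compact manifold is
\emph{$L^2$-acyclic} if all its $L^2$-Betti numbers vanish.

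\begin{introthm}\label{thm:obstruction}
If $W$ is an $L^2$-acyclic aspherical filling of
$M_{k_1}\sqcup\dots\sqcup M_{k_m}$, then
\[
\sigma(W)=\sum_{j=1}^m\Bigl(\sign(k_j)-\frac{k_j}{3}\Bigr).
\]
In particular, $k_1+\dots+k_m$ is divisible by 3.
\end{introthm}

The block $W_\gamma$ of \cite[Corollary~3.2 and Remark~3.3]{Cap25} is asserted to
be an $L^2$-acyclic aspherical filling of $\pm M_{4n}$ with signature 1. Since
$|1-4n/3|\neq1$ for every integer $n\geq1$, there is no such manifold. If the
Singer conjecture holds in dimension 4, then Theorem~\ref{thm:obstruction} also
answers Question~\ref{q:fill} in the negative (Corollary~\ref{cor:singer}).
Nothing else in this note depends on that conjecture, and no result of
\cite{Cap25} is used.

Section~\ref{sec:capping} treats the two known pieces and the region $a\geq3|b|$.
Section~\ref{sec:conjugation} constructs the third piece and proves
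Theorem~\ref{thm:main}. Section~\ref{sec:obstruction} proves
Theorem~\ref{thm:obstruction}.

\section{Capping off circle bundles}\label{sec:capping}

In this section we close up any suitable collection of pieces with a single torus
bundle.

We write $-M$ for $M$ with its orientation reversed. The oriented manifold $M_k$
determines $k$, and we have $-M_k=M_{-k}$ and $\sigma(\nu_k)=\sign(k)$. Let
\[
B=\begin{pmatrix}1&1\\0&1\end{pmatrix}\in\SL_2(\Z).
\]
Translations in the first coordinate of the torus commute with $B$. They make the
mapping torus $T(B^k)$ into a circle bundle over a torus with Euler number
$\pm k$, where the sign depends only on the convention for orienting mapping tori.
We choose the convention for which $T(B^k)=M_k$.

A \emph{block} is an aspherical filling $W$ of some
$M_{k_1}\sqcup\dots\sqcup M_{k_m}$ with $m\geq1$. We set $\mu(k)=\sign(k)-k/3$ and
\[
e(W)=\sum_j k_j,\qquad \rs(W)=\sigma(W)-\sum_j\mu(k_j).
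\]
Both quantities change sign with the orientation of $W$. Since $\mu$ is odd, the
signature of a closed oriented manifold glued from blocks is the sum of the values
of $\rs$ on these blocks.

\begin{lemma}\label{lem:bundle}
Let $m\geq1$ and $k_1+\dots+k_m\equiv0\pmod{12}$. There is a block $V$, which is a
torus bundle over a surface, such that
$\partial V=M_{k_1}\sqcup\dots\sqcup M_{k_m}$ and $\chi(V)=\rs(V)=0$.
\end{lemma}

\begin{proof}
The abelianization of $\SL_2(\Z)$ has order 12, so $B^{k_1}\cdots B^{k_m}$ is a
product of $g\geq1$ commutators. This relation defines a torus bundle $V$ over the
oriented surface of genus $g$ with $m$ boundary circles, with monodromy $B^{k_j}$
along the $j$-th circle. The homotopy sequence of the bundle shows that $V$ is
aspherical. It also shows that the boundary components are $\pi_1$-injective,
because the boundary circles are $\pi_1$-injective in the base. Clearly
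$\chi(V)=0$.

By Meyer's formula \cite[Satz~5]{Mey73}, a torus bundle over a compact oriented
surface with boundary monodromies $B^{k_j}$ has signature
$\varepsilon\sum_j\mu(k_j)$, where $\varepsilon=\pm1$ depends only on conventions.
To find $\varepsilon$, consider the bundle $V_0$ over a pair of pants $P$ with
monodromies $B$, $B$, $B^{-2}$. It is a circle bundle over $P\times S^1$, and the
associated disk bundle is a 5-manifold with boundary
$V_0\cup-\nu_1\cup-\nu_1\cup-\nu_{-2}$. Boundaries have signature zero, so
$\sigma(V_0)=1=2\mu(1)+\mu(-2)$. Thus $\varepsilon=1$.
\end{proof}

\begin{cor}\label{cor:closing}
Let $W_1,\dots,W_n$, $n\geq1$, be blocks with $\sum_i e(W_i)\equiv0\pmod{12}$.
There is a closed oriented connected aspherical 4-manifold $X$ with
\[
\chi(X)=\sum_i\chi(W_i),\qquad\sigma(X)=\sum_i\rs(W_i).
\]
\end{cor}

\begin{proof}
Take $V$ as in Lemma~\ref{lem:bundle} with $\partial V=\bigsqcup_i\partial W_i$,
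and attach all the $W_i$ to $-V$.
\end{proof}

Let $\HH$ be the complex hyperbolic plane, and let $\Gamma$ be a torsion-free
non-uniform lattice of holomorphic isometries. Suppose that $\HH/\Gamma$ has a
smooth toroidal compactification $Y$. Then $\HH/\Gamma=Y\setminus\Delta$, where
$\Delta$ is a disjoint union of elliptic curves $\Delta_j$ with
$\Delta_j^2=-k_j<0$, one for each cusp. Removing disjoint open horoball
neighborhoods of the cusps leaves a compact manifold $W$. We give it the complex
orientation and call it a \emph{truncated ball quotient}. The next computation is
that of \cite[Section~5]{DCG}.

\begin{lemma}\label{lem:ball}
A truncated ball quotient $W$ is a block, and $\rs(W)=\chi(W)/3>0$.
\end{lemma}

\begin{proof}
The manifold $W$ is a deformation retract of $\HH/\Gamma$, and its boundary
components are covered by horospheres. As $Y=W\cup\bigsqcup_j\nu_{-k_j}$, it is
a block with boundary $\bigsqcup_j M_{k_j}$, and $\chi(Y)=\chi(W)$.

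The proportionality theorem \cite{Mum77} states that $(K_Y+\Delta)^2=3\chi(W)>0$.
By adjunction $K_Y\cdot\Delta_j=k_j$, so $K_Y^2=3\chi(W)-\sum_jk_j$. The signature
theorem gives
\[
3\sigma(Y)=K_Y^2-2\chi(Y)=\chi(W)-\sum_jk_j.
\]
Each $\nu_{-k_j}$ has signature $-1$, whence
$\sigma(W)=\chi(W)/3+\sum_j(1-k_j/3)$.
\end{proof}

Let $\zeta=e^{\pi i/3}$ and $E=\CC/\Z[\zeta]$. The four curves $z=0$, $w=0$, $w=z$
and $w=\zeta z$ in $E\times E$ meet only at the origin. After blowing up this point
they become disjoint elliptic curves of self-intersection $-1$. By \cite{Hir84}
(see also \cite[Theorem~1.1]{DCS18}), their complement is a ball quotient, and the
blow-up is its toroidal compactification. Its truncation $W_H$ is a block with
\[
\chi(W_H)=1,\qquad\rs(W_H)=\tfrac13,\qquad e(W_H)=4.
\]

\begin{cor}\label{cor:cone}
The conclusion of Theorem~\ref{thm:main} holds whenever $a\equiv b\pmod2$ and
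$a\geq3|b|$.
\end{cor}

\begin{proof}
If $a=0$, take the 4-torus. Otherwise take $(a+3b)/2$ copies of $W_H$ and
$(a-3b)/2$ copies of $-W_H$. The sums of $\chi$, $\rs$ and $e$ over these blocks
are $a$, $b$ and $12b$, so Corollary~\ref{cor:closing} applies.
\end{proof}

\section{Dividing by conjugation}\label{sec:conjugation}

We now construct a block with $3\rs>\chi$, and then prove Theorem~\ref{thm:main}.

We need two standard consequences of the pinched negative curvature of $\HH$. There
are constants $\ell>\kappa>0$ for which the following hold.
\begin{enumerate}
\item[(A)] Consider a path made of geodesic segments, consecutive ones meeting at
angles at least $\pi/2$. If all segments except possibly the first and the last
have length at least $\ell$, then the path is at Hausdorff distance at most
$\kappa$ from the geodesic segment joining its endpoints.
\item[(B)] The closed convex hull of a set $Z\subseteq\HH$ lies within distance
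$\kappa$ of the union of the geodesic segments with endpoints in $Z$.
\end{enumerate}
In (A), subpaths of length at most $\ell$ are $(\sqrt2,0)$-quasigeodesics by the
CAT(0) law of cosines. So (A) follows from the local-to-global principle and the
stability of quasigeodesics \cite[Chapter~3]{CDP90}. In (B), the union of segments
is uniformly quasiconvex because triangles are thin, and the convex hull of a
quasiconvex set lies in a uniform neighborhood of it
\cite[Proposition~2.5.4]{Bow95}. We set
\[
D=\ell+2\kappa+1.
\]
The fixed set of an isometric involution $r$ of $\HH$ is a non-empty totally
geodesic submanifold, which we denote by $P_r$.

\begin{lemma}\label{lem:windmill}
Let $\Lambda$ be a discrete group of isometries of $\HH$ with a torsion-free
subgroup $\Gamma$ of index 2. Suppose that $d(P_r,P_t)\geq3D$ for all distinct
involutions $r,t\in\Lambda$. Then the topological space $\HH/\Lambda$ is
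aspherical, and the kernel of $\Gamma=\pi_1(\HH/\Gamma)\to\pi_1(\HH/\Lambda)$
contains no parabolic element.
\end{lemma}

\begin{proof}
Let $\cR$ be the set of involutions in $\Lambda$, which we may assume non-empty,
and let $N$ be the normal subgroup it generates. Point stabilizers in $\Lambda$ have
order at most 2, and a bounded set meets only finitely many $P_r$. We will show
that $N$ is a free product of groups of order 2.

Call $(G,C)$ a \emph{good pair} if $G$ is a subgroup of $N$, the set $C\subseteq\HH$
is non-empty, closed, convex and $G$-invariant, $C/G$ is compact, and
\[
d(C,P_r)\geq\ell\qquad\text{for all }r\in\cR\setminus G.
\]
If a point $o$ is at distance exactly $\ell$ from some $P_r$, then $(\{1\},\{o\})$
is good. Given a good pair $(G,C)$, put
\[
S=\{r\in\cR\setminus G: d(C,P_r)\leq D\},\qquad G'=\langle G,S\rangle,
\]
and let $C'$ be the closed 1-neighborhood of the closed convex hull of $G'C$. Since
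$C/G$ is compact, $S$ consists of finitely many $G$-conjugacy classes. Let
$r_1,\dots,r_n$ represent them.

\smallskip
\emph{Step 1: bridges.} Let $r\in S$. Compactness of $C/G$ and local finiteness of
the fixed sets show that there is a shortest segment $\beta_r=[x_r,p_r]$ from $C$ to
$P_r$. It is unique, since two of them would span a quadrilateral with all angles
at least $\pi/2$. It is orthogonal to $P_r$, so
$\beta_r\cup r\beta_r=[x_r,rx_r]$ is a geodesic segment of length at least $2\ell$.
At its two ends, this segment makes angles at least $\pi/2$ with all segments in
$C$ and in $rC$, respectively. For distinct $r,t\in S$ we have
\begin{equation}\label{eq:feet}
d(x_r,x_t)\geq3D-2D\geq\ell.
\end{equation}
If $g\in G$ commutes with $r$, then by uniqueness it fixes $p_r$, whose stabilizer
is $\{1,r\}$. As $r\notin G$, this forces $g=1$.

\smallskip
\emph{Step 2: $G'=G*\langle r_1\rangle*\dots*\langle r_n\rangle$.} An element of the
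abstract free product that is not in $G$ can be written as
$g_0s_1g_1\cdots s_mg_m$. Here $m\geq1$, $g_j\in G$, $s_j\in\{r_1,\dots,r_n\}$, and
$g_j\neq1$ whenever $s_j=s_{j+1}$. Its image in $G'$ is
\[
w=t_1\cdots t_m\,g_0\cdots g_m,\qquad\text{where }
t_j=(g_0\cdots g_{j-1})\,s_j\,(g_0\cdots g_{j-1})^{-1}\in S.
\]
The last observation of Step~1 gives $t_j\neq t_{j+1}$. Write $w_j=t_1\cdots t_j$
and $x_j=x_{t_j}$. For $y\in C$ and $y'\in wC=w_mC$, consider the broken geodesic
with successive vertices
\[
y,\quad x_1,\quad w_1x_1,\quad w_1x_2,\quad w_2x_2,\quad\dots,\quad
w_{m-1}x_m,\quad w_mx_m,\quad y'.
\]
It alternates between segments in the sets $w_jC$ and the segments
$w_{j-1}[x_j,t_jx_j]$. By Step~1 and \eqref{eq:feet}, it satisfies the hypotheses of
(A). If $w=1$, we may take $y'=y$. Then the whole path lies within $\kappa$ of $y$,
although it contains a geodesic segment of length at least $2\ell>2\kappa$. Hence
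$w\neq1$, as required.

\smallskip
\emph{Step 3: $(G',C')$ is good.} The paths of Step~2 lie in
\[
U=G'\cdot\Bigl(C\cup\bigcup_{r\in S}\beta_r\Bigr).
\]
By (A), every segment with endpoints in $G'C$ lies within $\kappa$ of $U$. By (B),
the set $C'$ lies within $2\kappa+1$ of $U$. Since $U$ is the union of the
$G'$-translates of a compact set, $C'/G'$ is compact.

Let $t\in\cR\setminus G'$ and $g\in G'$. Then $g^{-1}tg\notin G\cup S$, so
$d(gC,P_t)>D$. For $r\in S$, the segment $g\beta_r$ has length at most $D$ and ends
on the fixed set of $grg^{-1}\neq t$, so $d(g\beta_r,P_t)\geq2D$. Therefore
$d(U,P_t)\geq D$, and $d(C',P_t)\geq D-2\kappa-1=\ell$.

\smallskip
\emph{Step 4: conclusion.} Starting from $(\{1\},\{o\})$ and iterating, we obtain
good pairs $(G_j,C_j)$ such that $C_j$ contains the ball of radius $j$ about $o$.
Every $P_r$ meets some $C_j$, and then $r\in G_j$. So $N=\bigcup_jG_j$, and by
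Step~2 this is a free product of groups of order 2.

Thus $N$ acts with finite stabilizers on a Bass--Serre tree $\mathcal T$ whose
quotient is a tree, namely a star with one leaf for each factor. The space $\HH$ is
also an $N$-CW complex with finite stabilizers, as one sees by lifting a
$\Lambda/\Gamma$-equivariant triangulation of $\HH/\Gamma$. In both spaces every
finite subgroup has a contractible fixed set. Any two $N$-CW complexes with these
properties are equivariantly homotopy equivalent \cite[Theorem~1.9]{Lue05}. Hence
$\HH/N\simeq\mathcal T/N$ is contractible.

Since $N$ contains all point stabilizers, $\Lambda/N$ acts freely and properly
discontinuously on $\HH/N$. So $\HH/\Lambda$ is aspherical with fundamental group
$\Lambda/N$, and the kernel in the statement is $\Gamma\cap N$. Finally, $G_j$ acts
properly and cocompactly on the closed convex set $C_j$, so it contains no parabolic
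element \cite[II.6.2 and II.6.10]{BH99}. The same is then true of $N$.
\end{proof}

We apply this to congruence subgroups. Regard $\HH$ as the space of negative lines
for the Hermitian form
\[
h(z)=|z_1|^2+|z_2|^2-3|z_3|^2,
\]
and let $c$ be the isometry given by conjugating the coordinates. It is
antiholomorphic and preserves the orientation. For a positive multiple $m$ of 9,
let $\Gamma(m)$ consist of the matrices in $\SU(h)$ with entries in $\Z[i]$ that are
congruent to the identity modulo $m$. This is a neat, hence torsion-free, lattice,
whose cusps correspond to the orbits of isotropic lines in $\Q(i)^3$ \cite{Bor69}.
Cusps exist because $h(1+i,1,1)=0$, and neatness provides a smooth toroidal
compactification \cite{AMRT}. The involution $c$ normalizes $\Gamma(m)$, and we set
$\Lambda(m)=\Gamma(m)\rtimes\langle c\rangle$.

\begin{lemma}\label{lem:lattice}
The involution induced by $c$ on $\HH/\Gamma(m)$ preserves no cusp. If $m$ is large
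enough, then $\Lambda(m)$ satisfies the hypotheses of Lemma~\ref{lem:windmill}.
\end{lemma}

\begin{proof}
If a cusp is preserved, then $\gamma\bar v=uv$ for some $\gamma\in\Gamma(m)$, some
primitive isotropic $v\in\Z[i]^3$ and some unit $u$. Choose
$\alpha\in\{1,i,1+i,1-i\}$ with $\alpha/\bar\alpha=u$, and write $w=\alpha v=x+iy$
with $x,y\in\Z^3$. Then $\gamma\bar w=w$, so $y\equiv0\pmod9$. Now $h(w)=0$ gives
\[
x_1^2+x_2^2\equiv3x_3^2\pmod9.
\]
This forces 3 to divide $x_1$ and $x_2$, and then $x_3$. So 3 divides $w$. As 3 is
coprime to $\alpha$, this contradicts the primitivity of $v$.

In particular, the fixed set of $c$ in $\HH/\Gamma(9)$ is compact. Hence there is a
compact set $A\subseteq\HH$ such that $\Gamma(9)A$ contains $P_r$ for every
involution $r\in\Lambda(9)$. Only finitely many elements of $\Gamma(9)$ move some
point of $A$ by at most $6D$. For large $m$, the identity is the only one of them
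in $\Gamma(m)$. Since $\Gamma(m)$ is normal in $\Gamma(9)$, its non-trivial elements
then move every point of $\Gamma(9)A$ by more than $6D$.

Let $r,t\in\Lambda(m)$ be distinct involutions, and let $p\in P_r$ and $q\in P_t$.
Then $tr$ is a non-trivial element of $\Gamma(m)$, so
\[
6D<d(p,trp)=d(p,tp)\leq2\,d(p,q).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:quotient}
There is a block $W_c$ with $\rs(W_c)>0$ and $3\rs(W_c)>\chi(W_c)$.
\end{cor}

\begin{proof}
Fix a large $m$, and truncate $\HH/\Gamma(m)$ to a $c$-invariant manifold $W$. By
Lemma~\ref{lem:lattice}, the involution $c$ exchanges the components of $\partial W$
in pairs. Its fixed set $F$ is non-empty, as it contains the image of $[0:0:1]$.
Being the fixed set of an antiholomorphic isometric involution, $F$ is a totally
real, totally geodesic surface. It is closed, but possibly disconnected or
non-orientable. By the Gauss--Bonnet theorem, $f=-\chi(F)$ is positive.

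Since $F$ has codimension 2, the quotient $W_c=W/c$ is a smooth oriented manifold,
and $W\to W_c$ is a double cover branched along $F$. The boundary of $W_c$ has one
component for each pair of components of $\partial W$. Moreover, $W_c$ is a
deformation retract of $\HH/\Lambda(m)$, and the non-trivial elements of the cusp
subgroups of $\Gamma(m)$ are parabolic. So $W_c$ is a block by
Lemma~\ref{lem:windmill}. Counting cells gives
\[
2\chi(W_c)=\chi(W)-f.
\]

To compute the signature, close up $W$ with disk bundles that are exchanged in pairs
by $c$. On the resulting closed manifold $Y$, the signature theorem for involutions
\cite[Proposition~6.15]{AS68} reads
\[
2\sigma(Y/c)=\sigma(Y)+F\cdot F,
\]
where $F\cdot F$ is the normal Euler number of $F$ in $Y$. It does not require $F$
to be orientable. The complex structure $J$ identifies the tangent and normal
bundles of $F$, and for a tangent frame $(v_1,v_2)$ the frame $(v_1,v_2,Jv_1,Jv_2)$
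is negatively oriented. Hence $F\cdot F=-\chi(F)=f$.

Each disk bundle in $Y/c$, and each component of $\partial W_c$, occurs twice
upstairs. By Novikov additivity and Lemma~\ref{lem:ball},
\[
2\rs(W_c)=\rs(W)+f=\tfrac13\chi(W)+f>0.
\]
It follows that $3\rs(W_c)-\chi(W_c)=2f>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $a_0=12\chi(W_c)$ and $b_0=12\rs(W_c)$. These are even integers, because $\rs$
takes values in $\frac13\Z$. By Corollary~\ref{cor:quotient}, we have $b_0>0$ and
$3b_0-a_0\geq1$. Set $\lambda=3-1/b_0$.

Let $a\equiv b\pmod2$ and $a\geq\lambda|b|$. Reversing the orientation if necessary,
we may assume $b\geq0$. By Corollary~\ref{cor:cone}, we may also assume that
$n=3b-a$ is positive. The inequality $a\geq\lambda b$ says that $nb_0\leq b$. So the
integers $a'=a-na_0$ and $b'=b-nb_0$ have the same parity and satisfy
\[
b'\geq0,\qquad a'-3b'=n(3b_0-a_0-1)\geq0.
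\]
Take $12n$ copies of $W_c$, together with $(a'+3b')/2$ copies of $W_H$ and
$(a'-3b')/2$ copies of $-W_H$. The sums of $\chi$, $\rs$ and $e$ over these blocks
are $a$, $b$ and $12(n\,e(W_c)+b')$. Corollary~\ref{cor:closing} now gives $X$.
\end{proof}

\section{Obstructing small fillings}\label{sec:obstruction}

In this section we prove Theorem~\ref{thm:obstruction} and compare it with the
construction of \cite{Cap25}.

We use two facts about $L^2$-Betti numbers. First, a compact aspherical manifold
whose fundamental group has an infinite amenable normal subgroup is $L^2$-acyclic
\cite[Theorem~7.2]{Lue02}. This applies to the manifolds $M_k$ and to the bundles of
Lemma~\ref{lem:bundle}. Second, if a connected manifold $X$ is glued from blocks
$W_j$, then
\begin{equation}\label{eq:additive}
b_i^{(2)}(X)=\sum_jb_i^{(2)}(W_j)\qquad\text{for all }i.
\end{equation}
This follows from the Mayer--Vietoris sequence and induction
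\cite[Theorems~1.21 and~1.35]{Lue02}, since the blocks and their boundary components
are $\pi_1$-injective in $X$ and the latter are $L^2$-acyclic.

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Apply the construction of Corollary~\ref{cor:closing} to twelve copies of $W$. The
resulting closed manifold $X$ has signature $12\rs(W)$, and it is $L^2$-acyclic by
\eqref{eq:additive}. By \eqref{eq:atiyah} we get $\rs(W)=0$, which is the stated
formula. The divisibility follows because $\sigma(W)$ is an integer.
\end{proof}

Consequently, no choice of $L^2$-acyclic caps for the ball quotients of
\cite{Cap25} can produce a manifold with $\chi=\sigma>0$.

\begin{cor}\label{cor:barrier}
Let $X$ be a closed oriented manifold glued from $L^2$-acyclic blocks and truncated
ball quotients, the latter taken with either orientation. Then
$\chi(X)\geq3|\sigma(X)|$.
\end{cor}

\begin{proof}
An $L^2$-acyclic block has $\chi=0$, and it has $\rs=0$ by
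Theorem~\ref{thm:obstruction}. The other blocks have $\chi=3|\rs|$ by
Lemma~\ref{lem:ball}. Now sum over the blocks.
\end{proof}

\begin{cor}\label{cor:singer}
Assume the Singer conjecture for closed aspherical 4-manifolds. If $k$ is not
divisible by 3, then $M_k$ has no aspherical filling with $\chi=0$.
\end{cor}

\begin{proof}
The double of such a filling $W$ is closed and aspherical with $\chi=0$, so it is
$L^2$-acyclic by the Singer conjecture. By \eqref{eq:additive} so is $W$, which
contradicts Theorem~\ref{thm:obstruction}.
\end{proof}

\begin{rem}\label{rem:error}
The error in \cite{Cap25} is in the proof of Lemma~3.1 there, and it can be seen
directly. In the notation of that proof, the semi-bundle $N(\varphi)$ consists of two
twisted interval bundles $R$ and $R'$ over the Klein bottle, joined by a thickened
torus. Crossing it from $\partial R$ to $\partial R'$ changes the canonical
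coordinates by $\varphi$. Two copies of $N(\varphi)\times I$ are glued so that the
$R'$ of each copy meets the $R$ of the other, by maps inducing
$\tau=\operatorname{diag}(-1,1)$ on the tori.

A loop around the new torus bundle in the boundary therefore crosses \emph{both}
thickened tori from $R$ to $R'$. Up to conjugation and inversion, its monodromy is
$\tau\varphi\tau\varphi$, and not $\varphi\tau\varphi^{-1}\tau$ as stated. Since
$\tau B^k\tau=B^{-k}$, for $\varphi=B^k$ this boundary component is the 3-torus
rather than $T(B^{2k})$.

Gluing $R$ to $R$ and $R'$ to $R'$ by the same maps does produce $\pm T(B^{2k})$. But
then the other two boundary components are copies of $N(B^k)$ with the same
orientation. For $k\neq0$ this is a Nil manifold, which has no orientation-reversing
diffeomorphism, so identifying the two copies cannot give an oriented manifold.

The result of \cite{Cap25} on virtual fillings (Theorem~3 there) does not rely on
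this lemma and is not affected.
\end{rem}

\end{document}
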